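\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\title{Principal Component Projection and Sparse Linear Systems\\ Below the $mn$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an $n\times n$ linear system with $m$ nonzero entries can be solved in $\tilde O(mn^{1-c}+n^{2+\delta})$ bit operations, for every $\delta>0$ and some $c=c(\delta)>0$. The same bound holds for principal component projection and regression. The sparsity pattern is arbitrary, and the condition number, spectral gap and accuracy enter only through their logarithms. For $n^{1+2\delta}\le m\le n^{5/4}$, this improves polynomially on both fast matrix multiplication and the $O(mn)$ bound that dates from the conjugate gradient method and that Kelner recently attained in finite precision.

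The main tool is a data structure for matrix products. Two $n\times k$ matrices with $n^\delta\le k\le n$ can be preprocessed in $\tilde O(n^{1+\delta}k)$ time, which is almost their size, so that any entry of their product can be computed in $\tilde O(k/n^{c})$ time. We obtain a crude version of each entry by restricting a stored polynomial to an affine subspace, and sharpen it until its error has few terms.
\end{abstract}

\section{Introduction}

Frostig, Musco, Musco and Sidford \cite{FMMS} showed that a vector can be projected onto the top principal components of a matrix by solving linear systems, with no need to find the components. Projection is therefore as fast as the best linear system solver allows.

For an ill conditioned $n\times n$ matrix with $m$ nonzeros, there are two benchmarks. Dense methods take $n^{\omega+o(1)}$ time, where $\omega\le 9/4$ \cite{OAI}. Krylov methods multiply the matrix by $O(n)$ vectors and take $O(mn)$ arithmetic operations \cite{HS,Wie}. That many vectors are needed when the matrix is a black box \cite{DEM}. But a sparse matrix is not a black box, which leaves a basic question:

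\begin{quote}
\emph{Can we solve a sparse linear system, or project onto principal components, in less time than it takes to multiply the matrix by $n$ vectors one at a time?}
\end{quote}

We show that we can, for every sparsity pattern whose average degree is at least a fixed positive power of $n$.

\subsection{Motivation: projection with a small gap}

Given $A$ and $\lambda>0$, let $P_\lambda$ be the orthogonal projection onto the eigenvectors of $A^\T A$ with eigenvalue at least $\lambda$, and let $A_\lambda=AP_\lambda$. \emph{Principal component projection} asks for $P_\lambda y$, and \emph{principal component regression} (PCR) asks for $A_\lambda^\dagger b$. We say that $A$ has \emph{gap} $\gamma\in(0,1)$ at $\lambda$ if $A^\T A$ has no eigenvalue in $((1-\gamma)\lambda,(1+\gamma)\lambda)$.

The running times in \cite{FMMS,AL,JS} are polynomial in $1/\gamma$. Yet when many eigenvalues lie near the threshold, the gap is inverse polynomial in $n$ or smaller. In that regime the best previous bound is $\tilde O(\min\{mn,\,n^{\omega+o(1)}\})$. Its first term follows by combining a rational approximation of the step function with Kelner's solver \cite{Kel}.

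\subsection{A first approximation: restricting to a line}

Multiplying a sparse matrix by $k$ vectors is the transpose of computing selected inner products $\langle u_i,v_j\rangle$ between two lists of $k$-dimensional vectors. So we want to compute an inner product without reading either vector in full.

Regard the indices $i,j$ as points over a finite field. Choose polynomials with $F_\alpha(i)=u_i[\alpha]$ and $G_\alpha(j)=v_j[\alpha]$, and tabulate
\[
F(x,y)=\sum_\alpha x^\alpha F_\alpha(y/x),\qquad G(x,y)=\sum_\alpha x^{-\alpha}G_\alpha(y).
\]
On the line $y=ix+j$, the $\alpha$-th term of $F$ is $u_i[\alpha]x^\alpha$ plus terms of lower degree in $x$. The $\alpha$-th term of $G$ is $v_j[\alpha]x^{-\alpha}$ plus terms of lower degree in $1/x$. The average of $FG$ over the line is therefore $\langle u_i,v_j\rangle$ plus an error made of lower order terms.

The table is small, since there are far fewer points than lines. However, the error has as many terms as the inner product, so removing it saves nothing.

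\subsection{Main result: from inner products to projection}

The error can be \emph{sharpened} away. We use a product of $\Theta(\log n)$ lines, and a threshold polynomial that is flat to high order at the labels. This pushes the error so far down in degree that only a polynomially small fraction of the monomials can occur in it.

Below, all inputs are integers of at most $w$ bits, and $\lambda$ is a ratio of two such integers. The notation $\tilde O$ hides factors polynomial in $w$, $\log n$ and the logarithms of $\kappa$, $1/\gamma$ and $1/\epsilon$.

\begin{theorem}[Entries of a matrix product]\label{thm:entries}
For every $\delta>0$ there is $c>0$ with the following property. Matrices $U,V\in\Z^{n\times k}$ with $n^\delta\le k\le n$ can be preprocessed deterministically in $\tilde O(n^{1+\delta}k)$ time, after which any entry of $UV^\T$ can be computed in $\tilde O(k/n^c)$ time.
\end{theorem}

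\begin{corollary}[Sparse times dense]\label{cor:spmm}
With the same parameters, if $A\in\Z^{n\times n}$ has $m$ nonzeros, then $AV$ can be computed deterministically in $\tilde O\big((m/n^{c}+n^{1+\delta})\,k\big)$ time.
\end{corollary}

For square matrices, Theorem~\ref{thm:entries} gives preprocessing time $\tilde O(n^{2+\delta})$ and query time $\tilde O(n^{1-c})$, whatever the value of $\omega$. To apply Corollary~\ref{cor:spmm}, we give a solver that makes all of its matrix-vector products in blocks and at low precision.

\begin{theorem}[Sparse linear systems]\label{thm:solve}
For every $\delta>0$ there is $c>0$ with the following property. Given $A\in\Z^{n\times n}$ with $m$ nonzeros and condition number at most $\kappa$, and $b\in\Z^n$, a randomized algorithm uses $\tilde O(mn^{1-c}+n^{2+\delta})$ bit operations and, with probability at least $9/10$, returns $x$ with $\norm{x-A^{-1}b}\le\epsilon\norm{A^{-1}b}$.
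\end{theorem}

\begin{theorem}[Projection and regression]\label{thm:pcp}
Let $A$ have at most $n$ rows and columns, $m$ nonzeros, and gap $\gamma$ at $\lambda$. Within the same bound and with the same probability, one can compute $x$ and $x'$ with
\[
\norm{x-P_\lambda y}\le\epsilon\norm{y},\qquad \norm{x'-A_\lambda^\dagger b}_{A^\T A}\le\epsilon\norm{b}.
\]
\end{theorem}

\subsection{Related work}

Allen-Zhu and Li \cite{AL} reduced the number of ridge regressions in \cite{FMMS} from $\tilde O(\gamma^{-2})$ to $\tilde O(\gamma^{-1})$. Jin and Sidford \cite{JS} combined rational approximation with stochastic solvers. Our reduction from projection to linear systems uses Newman's rational function \cite{New} and is routine.

In finite precision, Peng and Vempala \cite{PV} and Nie \cite{Nie} solved sufficiently sparse systems faster than matrix multiplication. Kelner \cite{Kel} then obtained $\tilde O(mn)$ bit operations, which is the bound we improve. We take from his work the idea of perturbing the matrix so that Dixon's $p$-adic lifting \cite{Dix} becomes cheap. Our use of blocks follows Coppersmith \cite{Cop} and Eberly et al.\ \cite{EGGSV}. Lattice reduction was used for rational reconstruction of vectors in \cite{BS}.

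The closest predecessor of Theorem~\ref{thm:entries} is the work of Alman and Vassilevska Williams \cite{AV}. For $k\le n^{1/18}$, they compute any $n^2/\sqrt k$ entries of an $n\times k\times n$ product in polynomially less than $n^2$ time. See \cite{KL,Maj,Beyond} for simplifications and extensions. We borrow from \cite{AV} the plan of writing each entry as a shared part plus a short private part. To our knowledge, the shared part in these works costs $n^{2-\beta}$ for a small constant $\beta$. That is too much for matrices with at most $n^{5/4}$ nonzeros. Ours is almost linear in the input, and comes from a different identity.

The ingredients of that identity have their own history. Reading polynomials along lines, with multiplicities, is the basis of multiplicity codes \cite{KSY}. Counting monomials below the middle degree is the key step in \cite{CLP,EG}. Our threshold polynomial is a multilinear relative of the sharpening polynomial of \cite{FMMS}, which is flat to high order at $\pm1$.

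\subsection{Paper layout}
\begin{description}
\item Section~\ref{sec:prelim}: Notation and the standard results that we use.
\item Section~\ref{sec:apps}: Theorems~\ref{thm:solve} and~\ref{thm:pcp}, given a block solver and Corollary~\ref{cor:spmm}.
\item Section~\ref{sec:solver}: The block solver.
\item Section~\ref{sec:core}: Theorem~\ref{thm:entries} and Corollary~\ref{cor:spmm}. This is the core of the paper.
\item Section~\ref{sec:scope}: What the results do not give.
\end{description}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions.} We count bit operations on a random access machine and use quasi-linear integer arithmetic. Norms are Euclidean or spectral, and $\norm{x}_{A^\T A}=\norm{Ax}$. We assume $\delta\le1$ and $\epsilon<1/2$. Constants may depend on $\delta$, and $n$ is sufficiently large.

\paragraph{Lattices.} Let $\Lambda$ be a lattice of rank $d$ with successive minima $\lambda_i(\Lambda)$ and dual $\Lambda^*$. Then $\lambda_d(\Lambda)\lambda_1(\Lambda^*)\le d$ \cite{Ban}. Given a basis of $L$-bit integer vectors in $\Z^d$, the LLL algorithm uses $d^{O(1)}L$ operations on $O(dL)$-bit integers. It returns a basis whose first $i$ vectors have norm at most $2^{(d-1)/2}\lambda_i(\Lambda)$, for every $i$ \cite[Propositions 1.12 and 1.26]{LLL}.

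\paragraph{Continued fractions.} There is at most one fraction with denominator below $K$ within $1/(2K^2)$ of a given rational. It can be found in time quasi-linear in the bit length.

\paragraph{Transposition.} Suppose a circuit of additions and multiplications by constants computes a linear map over a commutative ring. Reversing its edges gives a circuit for the transposed map, of size linear in the number of gates, inputs and outputs \cite[Chapter 13]{BCS}.

\paragraph{Tensor products.} A Kronecker product of $h$ constant-size matrices can be applied one factor at a time. The cost is $O(h)$ times the size of the largest array that occurs. The following variant is standard \cite{HoS}, and we prove it in Appendix~\ref{app}.

\begin{lemma}[Interpolation on a down-set]\label{lem:interp}
Let $\cJ\subseteq\{0,\dots,\Delta-1\}^h$ be closed under decreasing coordinates. Let $\zeta_0,\dots,\zeta_{\Delta-1}$ be elements of a commutative ring whose pairwise differences are units. The coefficients of a polynomial $\sum_{\beta\in\cJ}a_\beta z^\beta$ can be computed from its values at the points $(\zeta_{\beta_1},\dots,\zeta_{\beta_h})$, $\beta\in\cJ$, by a linear circuit of size $O(h\Delta|\cJ|)$.
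\end{lemma}

\section{From block products to projection and regression}\label{sec:apps}

We prove the following lemma in Section~\ref{sec:solver}.

\begin{lemma}[Block solver]\label{lem:solver}
Let $M\in\Z^{n\times n}$ be nonsingular, $b\in\Z^n$ and $1\le k\le\sqrt n$. Let $W$ be an integer such that $2^W$ bounds $n$, $\norm{M}$, $\norm{M^{-1}}$, $\norm{b}$ and $1/\epsilon$. With probability at least $31/32$, one can compute $x$, with dyadic entries of $O(W)$ bits, such that $\norm{x-M^{-1}b}\le\epsilon\norm{M^{-1}b}$. The algorithm multiplies $M$ by $O(nW/k)$ matrices in $\{0,1\}^{n\times(k+1)}$ and uses $n^2(kW)^{O(1)}$ further bit operations.
\end{lemma}

The factor $k^{O(1)}$ is harmless, because Corollary~\ref{cor:spmm} works with any positive power of $n$ as the block size.

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
A nonzero integer matrix has norm at least $1$, so $\norm{A^{-1}}\le\kappa$ and we may take $W=\tilde O(1)$. Let $k=\lceil n^{\delta'}\rceil$, where $0<\delta'\le\delta/3$ is so small that the further operations in Lemma~\ref{lem:solver} number $\tilde O(n^{2+\delta})$. By Corollary~\ref{cor:spmm} with parameter $\delta'$, the products cost
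\[
\tilde O\big((n/k)\cdot(m/n^c+n^{1+\delta'})\,k\big)=\tilde O(mn^{1-c}+n^{2+\delta'}).\qedhere
\]
\end{proof}

The same argument applies when $M$ is a polynomial in $A^\T A$ of degree $\tilde O(1)$, with integer coefficients of $\tilde O(1)$ bits, and $W=\tilde O(1)$. By Horner's rule, a block product with $M$ then needs $\tilde O(1)$ block products with $A$ and $A^\T$, on numbers of $\tilde O(1)$ bits.

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
Assume $A\ne0$ and pad it with zeros to make it square. Write $\lambda=a_1/a_2$ and set $S=\lceil1/\gamma\rceil(a_2A^\T A-a_1I)$. The eigenvalues of $S$ have absolute value in $[1,2^s]$ for some $s=\tilde O(1)$, and $P_\lambda$ projects onto the positive ones. Let $\tau=O(\log(1/\epsilon))$ be even with $3^{-\tau}\le\epsilon/2$, and put
\[
f(z)=\prod_{i=0}^{s}(2^i+z)^\tau,\qquad M=f(S)+f(-S).
\]
If $1\le z\le2^s$, then every ratio $|2^i-z|/(2^i+z)$ is at most $1$, and one of them is at most $1/3$. Hence $0\le f(-z)\le3^{-\tau}f(z)$, and also $f(z)\ge1$. It follows that $M\succeq I$, that $\norm{M^{-1}f(S)}\le1$, and that $\norm{M^{-1}f(S)-P_\lambda}\le\epsilon/2$. Solving $Mx=f(S)y$ to relative error $\epsilon/2$ gives the projection.

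For PCR, choose a power of two $\mu\le\min\{1,\epsilon\lambda/3\}$ with $\log(1/\mu)=\tilde O(1)$. Use the projection algorithm to get $\tilde y$ with $\norm{\tilde y-P_\lambda A^\T b}\le\epsilon\sqrt\mu\,\norm{b}/3$. Let $x^*=(A^\T A+\mu I)^{-1}\tilde y$. The singular value decomposition gives
\[
\norm{A(A^\T A+\mu I)^{-1}}\le\mu^{-1/2},\qquad
\norm{(A^\T A+\mu I)^{-1}P_\lambda A^\T b-A_\lambda^\dagger b}_{A^\T A}\le\frac\mu\lambda\norm{b}.
\]
So $\norm{x^*-A_\lambda^\dagger b}_{A^\T A}\le2\epsilon\norm{b}/3$. Since $\norm{x^*}\le2\norm{A}\norm{b}/\mu$, it suffices to compute $x^*$ to relative error $\epsilon\mu/(6\norm{A}^2)$. After scaling by a power of two, this is one more integer system of the allowed form. The three solves fail with total probability at most $3/32$.
\end{proof}

\section{Solving a linear system with block products}\label{sec:solver}

We now prove Lemma~\ref{lem:solver}. Set $N=I+2^{2W+2}M$. Then $N\equiv I\pmod 2$ and $\norm{N^{-1}}\le1/(2^{W+2}-1)\le\epsilon/3$. Moreover,
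\[
2^{2W+2}N^{-1}b=M^{-1}b-N^{-1}M^{-1}b.
\]
It is therefore enough to compute $N^{-1}b$ exactly, and then to scale and round it.

Its entries have $O(nW)$ bits, so ordinary lifting takes $O(nW)$ steps. With $k$ extra right-hand sides, we can stop after $O(nW/k)$ steps, because some short integer combinations of the solutions have small denominators. We use the parameters
\[
\nu=2^{3W+3},\qquad K=2^{8+\lceil(3W+3)n/k\rceil},\qquad\Gamma=(2K\nu^3)^2,\qquad B=2^{k+2}(k+1)K\Gamma,
\]
and let $L$ be least with $2^L>8K^2\Gamma B$. Then $\nu\ge\max\{n,\norm N,\norm b\}$ and $L=O(nW/k)$.

\begin{algorithm}
\caption{(\textsc{block-solve}) Exact computation of $N^{-1}b$}\label{alg:solve}
\begin{algorithmic}[1]
\STATE Draw $U\in\Z^{k\times n}$ and $V_0\in\Z^{n\times k}$ with independent uniform entries in $\{0,\dots,K\nu^2-1\}$.
\STATE Put $V=[\,b\ \ V_0\,]$. Compute an integer matrix $\tilde X$ with $N\tilde X\equiv V\pmod{2^L}$.
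\STATE Run LLL on $\mathcal L=\{(z,y)\in\Z^{k+1}\times\Z^k:\ y\equiv U\tilde Xz\pmod{2^L}\}$.
\STATE Let the columns of $Z$ be the $z$-parts of the first $k+1$ basis vectors.
\STATE Round each entry of $\tilde XZ/2^L$ to the nearest fraction with denominator below $K$. Call the result $\Xi$.
\STATE \textbf{return} the first column of $(\tilde XZ-2^L\Xi)Z^{-1}$.
\end{algorithmic}
\end{algorithm}

\subsection{Lifting}

Write $V=R_0+\sum_{t<L}2^tV^{(t)}$, where $R_0=[\,b\ \ 0\,]$ and each $V^{(t)}$ is a $0/1$ matrix. For $t=0,\dots,L-1$ set
\[
D_t=(R_t+V^{(t)})\bmod 2,\qquad R_{t+1}=\tfrac12\big(R_t+V^{(t)}-ND_t\big).
\]
The matrices $R_t$ are integral because $N\equiv I\pmod2$, and their entries have $O(W)$ bits. Each step uses one block product. With $\tilde X=\sum_{t<L}2^tD_t$, the sum telescopes to $N\tilde X=V-2^LR_L$. Writing $X=N^{-1}V$ and $Y=-R_L$, we obtain
\begin{equation}\label{eq:lift}
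\tilde X=X+2^LN^{-1}Y,\qquad Y\text{ integral}.
\end{equation}
Note that $\norm X\le\Gamma$ and $\norm{UX}\le\Gamma$.

\subsection{Reconstruction}

The \emph{order} of a rational vector is the least positive integer whose product with it is integral. We prove the next lemma in Appendix~\ref{app}.

\begin{lemma}\label{lem:random}
With probability at least $63/64$, the following holds for every $\xi\in N^{-1}\Z^n$. If all coordinates of $U\xi$ are within $1/(2K)$ of integers, then $\xi$ has order less than $K$. The same statement holds with $N^\T,V_0^\T$ in place of $N,U$.
\end{lemma}

Assume that both events occur, which has probability at least $31/32$.

\paragraph{Short vectors exist.} Let $\Lambda=\{z\in\Z^{k+1}:Xz\in\Z^n\}$. Its dual is $\Z^{k+1}+X^\T\Z^n$, so every dual vector has the form $a+V^\T\eta$ with $a$ integral and $\eta\in N^{-\T}\Z^n$. Suppose such a vector has norm at most $1/(2K)$. By Lemma~\ref{lem:random}, $\eta$ has order $q<K$. The coordinates of the vector are then multiples of $1/q$, so they are all zero. Thus $\lambda_1(\Lambda^*)>1/(2K)$, and $\Lambda$ has $k+1$ independent vectors of norm at most $2(k+1)K$.

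For $z\in\Lambda$, the integer vector $\tilde Xz-Xz$ is mapped by $N$ to $2^LYz$. Since $\det N$ is odd, $\tilde Xz\equiv Xz\pmod{2^L}$, and so $(z,UXz)\in\mathcal L$. Hence $\lambda_{k+1}(\mathcal L)\le4(k+1)K\Gamma$. The lattice $\mathcal L$ has rank $2k+1$, so the first $k+1$ vectors returned by LLL have norm at most $B$.

\paragraph{Every short vector is useful.} Let $(z,y)\in\mathcal L$ have norm at most $B$, and put $\xi=N^{-1}Yz$. By \eqref{eq:lift},
\[
U\xi\equiv\frac{y-UXz}{2^L}\pmod{\Z^k},
\]
and the right side has norm at most $2\Gamma B/2^L<1/(2K)$. So $\xi$ has order $q<K$. The coordinates of the right side are then multiples of $1/q$, which forces $y=UXz$.

Thus $y$ is a linear function of $z$ on all short vectors, and the matrix $Z$ is nonsingular. Also $\norm{\tilde Xz/2^L-\xi}=\norm{Xz}/2^L<1/(2K^2)$, so Step~5 recovers $\xi$ exactly. By \eqref{eq:lift} again, $\tilde XZ-2^L\Xi=XZ$. The algorithm therefore returns the first column of $X$, which is $N^{-1}b$.

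\paragraph{Cost.} LLL costs $k^{O(1)}\tilde O(L^2)$. Outside the block products, all other steps use $nk^{O(1)}$ arithmetic operations or continued fraction computations on numbers of $k^{O(1)}L$ bits, together with $O(nkL)$ operations on $O(W)$-bit numbers. The total is $n^2(kW)^{O(1)}$. This proves Lemma~\ref{lem:solver}. \qed

\section{Computing inner products without reading the vectors}\label{sec:core}

The geometry that we use lives over a prime field of constant size. We first work modulo a power of one such prime, and combine several primes in Section~\ref{sub:crt}.

\begin{lemma}[One prime]\label{lem:prime}
Fix $\delta\in(0,1]$. There are constants $p_0,a>0$ such that, for each fixed prime $p\ge p_0$, there is $c_p>0$ with the following property. For all large $n$ there are integers $D\le n^\delta$ and $s$, with $n^{a/p}\le p^s\le n^{O(1)}$, such that over $R=\Z/p^s$:
\begin{enumerate}
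\item any vectors $u_1,\dots,u_n,v_1,\dots,v_n\in R^D$ can be preprocessed in $\tilde O(n^{1+\delta}D)$ time;
\item any $\langle u_i,v_j\rangle$ can then be computed in $\tilde O(D/n^{c_p})$ time.
\end{enumerate}
Once the $v_j$ are fixed, both stages are linear circuits in the $u_i$, which can be written down within the same time bounds.
\end{lemma}

\subsection{Labels and monomials}

Set
\[
r=\lceil2/\delta\rceil,\qquad\rho=1/\lceil12/\delta\rceil,\qquad\Delta=p-1,\qquad C=\lfloor\rho\Delta/(2r)\rfloor.
\]
Choose $p_0$ so that $C\ge4p^{1-\rho}$ and $p^\rho\ge2$ for all $p\ge p_0$. Let $h$ be the least multiple of $1/\rho$ with $p^{(1-4\rho)rh}\ge n$, and set
\[
t=\rho h,\qquad s=1+\lfloor t/(2p)\rfloor.
\]
Then $p^{(1-4\rho)rh}=\Theta(n)$ and $h=\Theta(\log n)$. Since $p^{rh}\ge n$, we have $p^s\ge p^{\rho h/(2p)}\ge n^{a/p}$ with $a=\rho/(2r)$.

\paragraph{Labels.} Let $\Sigma=\{0,\dots,C-1\}^r\subseteq\F_p^r$. We identify the indices $1,\dots,n$ with words $i=(i_1,\dots,i_h)\in\Sigma^h$ at pairwise Hamming distance at least $3t$. Greedy selection finds such words, because a ball of radius $3t$ has at most $2^h|\Sigma|^{3t}$ elements and
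\[
\frac{|\Sigma|^{h-3t}}{2^h}\ge\frac{(4p^{1-\rho})^{(1-3\rho)rh}}{2^h}\ge p^{(1-4\rho)rh}\ge n.
\]
By marking the ball around each chosen word, this takes $\tilde O(p^{rh})$ time.

\paragraph{Monomials.} Let $\chi(x)=x^{p^{s-1}}\bmod p^s$ be the Teichm\"uller character $\F_p^*\to R^*$. It is multiplicative and satisfies $\chi(x)\equiv x\pmod p$, so its values have unit differences. For $x\in(\F_p^*)^h$ and $\alpha\in\{0,\dots,\Delta-1\}^h$, write
\[
\chi^{\pm\alpha}(x)=\prod_\ell\chi(x_\ell)^{\pm\alpha_\ell},\qquad|\alpha|=\sum_\ell\alpha_\ell.
\]
The $\chi^\alpha$ form a basis of the $R$-valued functions on $(\F_p^*)^h$, and
\begin{equation}\label{eq:orth}
\Delta^{-h}\sum_x\chi^\alpha(x)\chi^{-\beta}(x)=\mathbf 1[\alpha=\beta].
\end{equation}
Call a coordinate $\ell$ \emph{good} for $\alpha$ if $\alpha_\ell\ge rC$. With $e=\lfloor h(\Delta-1)/2\rfloor$, define
\[
\cS=\{\alpha:\ |\alpha|=e,\text{ and all but at most }t\text{ coordinates are good}\},\qquad
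\cJ=\{\beta:\ |\beta|\le e-t/2\}.
\]
These sets are disjoint. We put $D=|\cS|$ and index the coordinates of our vectors by $\cS$. The data will sit on $\cS$ and the error on $\cJ$.

The middle layer $|\alpha|=e$ is a largest layer, so it has at least $\Delta^h/(h\Delta)$ elements. In a uniformly random $\alpha$, each coordinate fails to be good with probability $rC/\Delta\le\rho/2$. By Hoeffding's inequality, more than $t$ fail with probability at most $\exp(-\rho^2h/2)$. The same inequality bounds $|\cJ|$. For large $n$ we get
\begin{equation}\label{eq:sizes}
D\ge\frac{\Delta^h}{2hp},\qquad|\cJ|\le\Delta^h\exp\Big(-\frac{\rho^2h}{2p^2}\Big).
\end{equation}
Also $D\le p^h=O(n^{3/(2r)})$, so $D\le n^\delta$.

\subsection{The sharpening polynomial}

For $\sigma\in\Sigma$, take the product of univariate Lagrange polynomials over $\F_p$ that equals $1$ at $\sigma$ and $0$ on the rest of $\Sigma$. Its total degree is less than $rC$. Let $L_\sigma:\F_p^r\to R$ be its lift with values in $\{0,\dots,p-1\}$. On $\Sigma$, this lift is exactly the indicator of $\sigma$.

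For $\alpha\in\cS$, let $\Theta_\alpha(z_1,\dots,z_h)$ be the multilinear integer polynomial whose value on $\{0,1\}^h$ is $1$ if fewer than $t$ of the good coordinates are zero, and $0$ otherwise. It involves only the good coordinates.

\begin{lemma}[Flatness]\label{lem:flat}
Let $i,i'$ be labels, and let $z_\ell=\mathbf 1[i_\ell=i'_\ell]$. Then there are integers $\theta_T$ such that
\[
\Theta_\alpha(z+\eta)=\mathbf 1[i=i']+\sum_{T}\theta_T\prod_{\ell\in T}\eta_\ell,
\]
where $T$ ranges over sets of at least $t$ good coordinates.
\end{lemma}
\begin{proof}
If $i=i'$, then $z$ has no zeros. Otherwise it has at least $3t-t=2t$ zeros in good coordinates. In both cases, $\Theta_\alpha$ equals $\mathbf 1[i=i']$ at all Boolean points within distance $t-1$ of $z$. By multilinearity, the coefficient of $\prod_{\ell\in T}\eta_\ell$ is, up to sign, the alternating sum of $\Theta_\alpha$ over the Boolean points that agree with $z$ outside $T$. This sum vanishes when $0<|T|<t$.
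\end{proof}

\subsection{The identity}

For $x\in(\F_p^*)^h$ and $y\in(\F_p^r)^h$, define
\begin{align*}
F(x,y)&=\sum_{i}\sum_{\alpha\in\cS}u_i[\alpha]\,\chi^\alpha(x)\;\Theta_\alpha\big(L_{i_1}(y_1/x_1),\dots,L_{i_h}(y_h/x_h)\big),\\
G(x,y)&=\sum_{j}\sum_{\alpha\in\cS}v_j[\alpha]\,\chi^{-\alpha}(x)\;\Theta_\alpha\big(L_{j_1}(y_1),\dots,L_{j_h}(y_h)\big).
\end{align*}
Write $ix+j$ for the point $y$ with $y_\ell=x_\ell i_\ell+j_\ell\in\F_p^r$. Also put
\[
u_i(x)=\sum_{\alpha\in\cS}u_i[\alpha]\chi^\alpha(x),\qquad v_j(x)=\sum_{\alpha\in\cS}v_j[\alpha]\chi^{-\alpha}(x).
\]

\begin{lemma}[Restriction]\label{lem:restrict}
For any labels $i,j$, there are $f_\beta,g_\beta\in R$ such that, for all $x$,
\[
F(x,ix+j)=u_i(x)+\sum_{\beta\in\cJ}f_\beta\chi^\beta(x),\qquad
G(x,ix+j)=v_j(x)+\sum_{\beta\in\cJ}g_\beta\chi^{-\beta}(x).
\]
Consequently,
\begin{equation}\label{eq:main}
\langle u_i,v_j\rangle=\Delta^{-h}\sum_x(FG)(x,ix+j)-\sum_{\beta\in\cJ}f_\beta g_\beta.
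\end{equation}
\end{lemma}
\begin{proof}
Consider the term of $F$ indexed by $i'$ and $\alpha$. The $\ell$-th argument of $\Theta_\alpha$ is $L_{i'_\ell}(i_\ell+j_\ell/x_\ell)$. Modulo $p$, this is a polynomial in $1/x_\ell$ of degree less than $rC$, with constant term $\mathbf 1[i_\ell=i'_\ell]$. Over $R$ it can therefore be written as $\mathbf 1[i_\ell=i'_\ell]+\eta_\ell$, where
\[
\eta_\ell=\sum_{d=1}^{rC}a_{\ell,d}\,\chi(x_\ell)^{-d}+p\,\phi_\ell(x_\ell)
\]
for some $a_{\ell,d}\in R$ and some function $\phi_\ell:\F_p^*\to R$.

Apply Lemma~\ref{lem:flat}. The constant terms, summed over $i'$ and $\alpha$, give $u_i(x)$. Every other term is a multiple of $\chi^\alpha\prod_{\ell\in T}\eta_\ell$, where $T$ consists of at least $t$ good coordinates. Expand this product into monomials $\chi^\beta$. Each $\ell\in T$ contributes in one of two ways.
\begin{itemize}
\item It contributes $\chi(x_\ell)^{-d}$. This lowers the exponent by at least $1$. The exponent does not wrap around modulo $\Delta$, since $d\le rC\le\alpha_\ell$.
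\item It contributes $p\phi_\ell$. The exponent may become anything in $\{0,\dots,\Delta-1\}$, so it rises by at most $\Delta-1$.
\end{itemize}
Since $p^s=0$ in $R$, a nonzero term has at most $s-1$ contributions of the second kind. Hence
\[
|\beta|\le e-(t-s+1)+(s-1)(\Delta-1)=e-t+(s-1)\Delta\le e-t/2,
\]
so $\beta\in\cJ$.

For $G$, the $\ell$-th argument is $L_{j'_\ell}(j_\ell+x_\ell i_\ell)$. Modulo $p$, it is a polynomial in $x_\ell$ with constant term $\mathbf 1[j_\ell=j'_\ell]$. The same proof applies with $\chi$ replaced by $\chi^{-1}$. Finally, \eqref{eq:main} follows from \eqref{eq:orth} and $\cS\cap\cJ=\emptyset$.
\end{proof}

\subsection{The data structure}

\begin{proof}[Proof of Lemma~\ref{lem:prime}]
We store three kinds of tables.

\emph{The values of $F$ and $G$.} Expand $\Theta_\alpha(z)=\sum_{T\subseteq[h]}\theta_{\alpha,T}\prod_{\ell\in T}z_\ell$. Each coefficient is zero or an alternating sum of at most $h+1$ binomial coefficients. Fix $T$, and consider the array $(\theta_{\alpha,T}\,u_i[\alpha])$, extended by zeros to $(\Sigma\times\{0,\dots,\Delta-1\})^h$. Its contribution to $F$ is its image under a Kronecker product. The $\ell$-th factor has rows indexed by $(x_\ell,y_\ell)$ and columns indexed by $(i_\ell,\alpha_\ell)$. Its entries are $\chi(x_\ell)^{\alpha_\ell}L_{i_\ell}(y_\ell/x_\ell)$ if $\ell\in T$, and $\chi(x_\ell)^{\alpha_\ell}$ otherwise. Both dimensions of each factor are at most $p^{r+1}$. So $F$ can be tabulated in $\tilde O(2^hp^{(r+1)h})$ time, and so can $G$.

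\emph{The values of all $u_i(x)$ and $v_j(x)$.} These are also images under Kronecker products, and cost $\tilde O(n\Delta^h)\le\tilde O(p^{(r+1)h})$.

\emph{Partial sums of $FG$.} Form the pointwise product $FG$. For $\ell=1,\dots,t$ in turn, replace the index $(x_\ell,y_\ell)$ by an index $(i_\ell,j_\ell)\in\Sigma^2$, by summing over the $\Delta$ points with $y_\ell=x_\ell i_\ell+j_\ell$. Every array that occurs has size at most $p^{(r+1)h+rt}$.

Since $2^h\le p^t$, the total time is $\tilde O(p^{(r+1)h+rt})$. We have $\Delta^h\ge p^h/2^h\ge p^{h-t}$, so \eqref{eq:sizes} gives $p^h=\tilde O(Dp^t)$. The preprocessing time is thus
\[
\tilde O\big(D\,p^{rh+(r+1)t}\big)\le\tilde O\big(D\,p^{(1+2\rho)rh}\big)=\tilde O\big(D\,n^{(1+2\rho)/(1-4\rho)}\big)\le\tilde O(Dn^{1+\delta}).
\]
The last step uses $(1+2\rho)/(1-4\rho)\le1+9\rho$ and $\rho\le\delta/12\le1/12$.

A query $(i,j)$ evaluates \eqref{eq:main}. The first sum is a sum of $\Delta^{h-t}$ stored partial sums. For the second, enumerate $\F_p^*$ as $\xi_0,\dots,\xi_{\Delta-1}$. Look up
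\[
F(x,ix+j)-u_i(x)\quad\text{and}\quad G(x,ix+j)-v_j(x)
\]
at the $|\cJ|$ points $x=(\xi_{\beta_1},\dots,\xi_{\beta_h})$, $\beta\in\cJ$. By Lemma~\ref{lem:restrict}, both functions are polynomials supported on $\cJ$. Lemma~\ref{lem:interp}, with nodes $\chi(\xi_d)$ and $\chi(\xi_d)^{-1}$ respectively, returns all $f_\beta$ and $g_\beta$. The query time is $\tilde O(\Delta^{h-t}+|\cJ|)$. By \eqref{eq:sizes} and $h=\Theta(\log n)$, this is $\tilde O(D/n^{c_p})$ for some $c_p>0$.

The addresses read depend only on $i$ and $j$. Once the $v_j$ are fixed, $G$ and the $g_\beta$ are constants, and every remaining operation is linear in the $u_i$.
\end{proof}

\subsection{From one prime to the integers}\label{sub:crt}

A single prime gives only the small modulus $n^{a/p}$. But the sum of the reciprocals of the primes diverges. So we can fix a finite set $\mathcal P$ of primes, all at least $p_0$ and depending only on $\delta$, with $\sum_{p\in\mathcal P}a/p\ge4$. The product of their moduli is at least $n^4$. Let $c=\min_{p\in\mathcal P}c_p$.

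\begin{proof}[Proof of Theorem~\ref{thm:entries}]
By splitting entries into signed base-$n$ digits, at the cost of a factor $O(w^2)$, we may assume that they have absolute value less than $n$. The entries of $UV^\T$ then have absolute value at most $n^3$. By the Chinese remainder theorem, they are determined by their residues.

For each $p\in\mathcal P$, cut the $k$ columns into $\lceil k/D\rceil\le2k/D$ slices of width $D$, padding the last slice with zeros. Apply Lemma~\ref{lem:prime} to each slice and add the answers. Preprocessing takes $\tilde O(n^{1+\delta}k)$ time, and a query takes $\tilde O(k/n^c)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spmm}]
As above, it suffices to treat one prime and one slice $v_1,\dots,v_n\in R^D$ of the rows of $V$. Let $E$ be the support of $A$. Lemma~\ref{lem:prime} gives a linear circuit of size $\tilde O(n^{1+\delta}D+mD/n^c)$ for the map
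\[
(u_1,\dots,u_n)\longmapsto\big(\langle u_i,v_j\rangle\big)_{(i,j)\in E}.
\]
Its transpose sends $(A_{ij})_{(i,j)\in E}$ to $\big(\sum_jA_{ij}v_j\big)_{i\le n}$, which is the desired slice of $AV$. We evaluate the reversed circuit and combine the results over all slices and primes.
\end{proof}

\section{Scope of the results}\label{sec:scope}

The results are asymptotic, and we report no experiments. The set $\mathcal P$ contains primes that are doubly exponential in $1/\delta^2$, so $c$ is extremely small and the algorithms are not practical.

We obtain no improvement when $m=n^{1+o(1)}$. In particular, whether systems with $O(n)$ nonzeros can be solved in $n^{2-\Omega(1)}$ time remains open. When $m$ is well above $n^{5/4}$, dense methods are faster.

The lower bounds for matrix-vector algorithms \cite{DEM} are not contradicted. Algorithm~\ref{alg:solve} multiplies by more than $n$ vectors in all. The saving comes from spending less than $m$ operations on each of them.

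\appendix
\section{Omitted proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
The leading principal minors of the Vandermonde matrix $(\zeta_a^{\,b})_{a,b<\Delta}$ are units. It therefore factors as $T_1T_2$, where $T_1$ is lower triangular, $T_2$ is upper triangular, and both are invertible. Evaluation on the full grid is the map $T_1^{\otimes h}T_2^{\otimes h}$.

Since $\cJ$ is closed under decreasing coordinates, two facts hold. Applying a lower triangular matrix along one coordinate gives entries on $\cJ$ that depend only on entries on $\cJ$. Applying an upper triangular matrix along one coordinate preserves the property of being supported on $\cJ$.

Start from the given values and apply $T_1^{-1}$ along each coordinate, computing only the entries on $\cJ$. By the first fact, this gives the restriction of $T_2^{\otimes h}a$ to $\cJ$. By the second, that array vanishes elsewhere. Now apply $T_2^{-1}$ along each coordinate to obtain $a$. Each of the $2h$ steps costs $O(\Delta|\cJ|)$.
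\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
The group $\mathcal G=N^{-1}\Z^n/\Z^n$ has $|\det N|\le\nu^n$ elements. Take a nonzero element, with representative $\xi\in[-\frac12,\frac12]^n$. Then $N\xi$ is a nonzero integer vector, so $\norm\xi\ge1/\nu$. Hence some coordinate of $\xi$ is at distance at least $\nu^{-2}$ from $\Z$.

Now fix $\xi\in\mathcal G$ of order at least $K$, and let $u$ be a row of $U$. For $0<|q|<K$, the element $q\xi$ is nonzero. Summing the geometric series in a coordinate where it is far from $\Z$ gives
\[
\big|\mathbb E\,e^{2\pi\mathrm iq\langle u,\xi\rangle}\big|\le\frac1{2\cdot K\nu^2\cdot\nu^{-2}}=\frac1{2K}.
\]
Consider the Fej\'er kernel
\[
\Phi(\theta)=\Big|\frac1K\sum_{a=0}^{K-1}e^{2\pi\mathrm ia\theta}\Big|^2=\sum_{|q|<K}\frac{K-|q|}{K^2}\,e^{2\pi\mathrm iq\theta}.
\]
It is nonnegative, and it is at least $4/\pi^2$ when $\theta$ is within $1/(2K)$ of an integer. Its coefficients sum to $1$, so $\mathbb E\,\Phi(\langle u,\xi\rangle)\le1/K+1/(2K)$. By Markov's inequality, $\langle u,\xi\rangle$ is within $1/(2K)$ of an integer with probability at most $3\pi^2/(8K)<4/K$.

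The $k$ rows of $U$ are independent. A union bound over $\mathcal G$ gives failure probability at most $\nu^n(4/K)^k\le64^{-k}\le1/64$. The proof for $N^\T$ and $V_0^\T$ is identical.
\end{proof}

\end{document}
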